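\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=100pt]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=black,urlcolor=blue]{hyperref}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\leb}{\mathrm{Leb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\loc}[1]{\mathord{\downarrow}_{#1}}
\newcommand{\diffloc}{\diff^{1+}_{\rm loc}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
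\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Stable local ergodicity from expansion alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fakhari, Nassiri and Rajabzadeh extended Sullivan's ergodicity theorem for expanding minimal group actions from the circle to all closed manifolds, under an extra hypothesis which produces quasi-conformal orbits. We give a short, elementary proof of their theorem and of the local result behind it. The proof rests on one inequality for a transfer operator weighted by a partition of unity. It needs no control on the shape of iterated balls, and it shows that the extra hypothesis can be dropped. We also recover their examples on arbitrary manifolds and on spheres, and answer one of their questions by exhibiting a stably ergodic semigroup with no quasi-conformal orbit-branch.
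\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed Riemannian manifold of dimension $d$, let $\alpha>0$, and let $G\subseteq\diff^{1+\alpha}(M)$ be a semigroup. Its action is \emph{minimal} when all orbits are dense. It is \emph{ergodic} when each measurable set $S$ satisfying $g(S)\subseteq S$ mod $0$ for all $g\in G$ is null or conull. Null sets always refer to the Lebesgue measure $\leb$, which need not be preserved. The action is \emph{stably ergodic} when $G$ has a finite subset all of whose sufficiently $\cC^1$-small perturbations in $\diff^{1+\alpha}(M)$ generate ergodic semigroups.

Sullivan's expansion argument shows that a minimal group of $\cC^{1+\alpha}$ circle diffeomorphisms is ergodic if every point is expanded by some element of the group \cite{SS,Navas}. One magnifies a small ball around a density point of an invariant set until it reaches a definite size. The same argument applies to conformal actions in any dimension \cite{DK,BFMS}. Without conformality it breaks down, because the ball may become long and thin. Fakhari, Nassiri and Rajabzadeh overcame this by finding orbits along which balls stay almost round. Their main theorem is the following, where $m(D)=\|D^{-1}\|^{-1}$ and $\hat D_xg=|\det D_xg|^{-1/d}D_xg$.

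\begin{theorem}[{\cite[Theorem A]{FNR}}]\label{thm:FNR}
Suppose that a group $G\subseteq \diff^{1+\alpha}(M)$ acts minimally, and that to each unit tangent vector $(x,v)$ there corresponds $g\in G$ with $m(D_xg)>1$ and $\|\hat D_xg|_{v^\perp}\|<1$. Then $G$ is stably ergodic.
\end{theorem}

The purpose of this paper is to give a simpler proof. The condition on $v^\perp$ plays no part in it, so we obtain Sullivan's theorem in every dimension under its original hypotheses.

\begin{theoremain}\label{thm:global}
Let $G\subseteq\diff^{1+\alpha}(M)$ be a semigroup such that $G^{-1}$ acts minimally on the closed manifold $M$. If every $x\in M$ admits some $g\in G$ with $m(D_xg)>1$, then $G$ is stably ergodic.
\end{theoremain}

For a group $G^{-1}=G$, so Theorem \ref{thm:global} contains Theorem \ref{thm:FNR}. It also removes the conformality assumption from \cite[Theorem B]{BFMS}. Earlier non-conformal results of this kind assume a Markov partition \cite{EGZ}, or concern uniformly expanding semigroups of endomorphisms \cite{BF}. For volume-preserving actions there are ergodicity criteria of a different nature; see \cite{DDZ} and its references.

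With only expansion to check, the two main applications in \cite{FNR}, Theorems B and C there, also have short proofs.

\begin{theoremain}\label{thm:pair}
On any closed connected manifold there are two $\cC^\infty$ diffeomorphisms $f,g$ such that every pair in $\diff^{1+\alpha}(M)$ sufficiently $\cC^1$-close to $(f,g)$ generates an ergodic semigroup.
\end{theoremain}

\begin{theoremain}\label{thm:sphere}
Let $d\geq1$ and let $G\subseteq \mathrm{SL}(d+1,\R)$ be a finitely generated group whose closure properly contains $\mathrm{SO}(d+1)$. The action $x\mapsto Ax/|Ax|$ of $G$ on $\Sph^d$ is stably ergodic and $\cC^1$-robustly minimal.
\end{theoremain}

Theorem \ref{thm:global} also applies where there are no quasi-conformal orbits at all. The next result answers \cite[Question 7.4]{FNR} affirmatively.

\begin{theoremain}\label{thm:no-qc}
There is a finite family $\cF\subseteq\diff^\infty(\T^2)$ such that every family in $\diff^{1+\alpha}(\T^2)$ sufficiently $\cC^1$-close to $\cF$ generates an ergodic semigroup with no quasi-conformal orbit-branch at any point.
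\end{theoremain}

\subsection{Expanding blenders}
As in \cite{FNR}, the global results come from a local one. Here $M$ need not be compact, and $\diffloc(M)$ denotes the set of diffeomorphisms between open subsets of $M$ that are $\cC^{1+\alpha}$ for some $\alpha>0$.

\begin{definition}\label{def:blender}
Let $V\subseteq M$ be a non-empty open set with compact closure and let $\cF\subseteq\diffloc(M)$. We call $(V,\cF)$ an \emph{expanding blender} if for each $x\in\overline V$ some $f\in\cF$ is defined at $x$ and satisfies
\[f(x)\in V\qquad\text{and}\qquad m(D_xf)>1.\]
\end{definition}

\begin{theoremain}\label{thm:local}
For every expanding blender $(V,\cF)$ there are a finite family $\cF_0\subseteq\cF$ and a radius $r>0$ with the following property. If $\tilde\cF_0\subseteq\diffloc(M)$ is sufficiently $\cC^1$-close to $\cF_0$, and $S$ is a measurable $\tilde\cF_0\loc V$-invariant set with $\leb(S\cap V)>0$, then $\leb(B\setminus S)=0$ for some ball $B\subseteq V$ of radius $r$.
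\end{theoremain}

This contains the local theorem of \cite{FNR}, Theorem F there, including the uniformity of $r$. That theorem has the same conclusion for \emph{quasi-conformal blenders}. In such a blender all maps of $\cF$ are expanding, and $V$ is the projection of a relatively compact open set $\cW$ of unit-volume frames such that each frame in $\overline\cW$ is sent into $\cW$ by the normalized derivative of some $f\in\cF$. Each point of $\overline V$ lies under a frame of $\overline{\cW}$, so forgetting the frames gives Definition \ref{def:blender}.

The proof in \cite{FNR}, the only earlier one we know of, constructs quasi-conformal orbits in the frame bundle, compares long non-linear compositions along them with their linear parts, and then applies bounded distortion at a density point. We replace all of this by Lemma \ref{lem:key}. Rather than select an orbit, we distribute mass among the available expanding maps by a smooth partition of unity. We measure the regularity of a density by integrating its infimum over balls of radius $s$. One step of the dynamics enlarges $s$ by a fixed factor and loses only a proportion $O(s^\alpha)$ of this integral, and these losses are summable. The only geometric fact needed is that a contraction sends a ball \emph{into} a smaller ball. The shape of the image is irrelevant.

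The tools have precedents. The operator is that of a random map with position dependent probabilities \cite{BG}; weighted sums of local contractions also appear in \cite{Ruelle}. Lemma \ref{lem:key} is a one-sided, multiplicative version of the Lasota--Yorke inequality \cite{LY} for the oscillation seminorms of Keller \cite{Keller} and Saussol \cite{Saussol}. Saussol also uses such regularity to bound a density from below on a ball. What we add is the observation that the overlaps in Definition \ref{def:blender} allow smooth weights, so that the discontinuity terms of the piecewise expanding theory never arise. The passage from local to global ergodicity is the usual one \cite{BFMS,FNR}. For Theorem \ref{thm:pair} we borrow from \cite{HN,FNR} the idea of pairing a gradient-like map with a modified conjugate of its inverse.

\medskip
\noindent{\bf Organization.}
Section \ref{sec:def} fixes notation. Theorem \ref{thm:local} is proved in Section \ref{sec:local}, and Theorem \ref{thm:global} in \S\ref{sec:proofA}. These two parts form the whole proof of the main theorem. The rest of Section \ref{sec:global} treats Theorems \ref{thm:pair} and \ref{thm:sphere}, and Section \ref{sec:questions} contains Theorem \ref{thm:no-qc} and a question.

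\section{Preliminary definitions and notations}\label{sec:def}

Manifolds have no boundary. We write $B(x,s)$ for the open ball in the Riemannian distance, and all integrals are taken with respect to $\leb$. For a family $\cF$ of maps, $\cF(U)=\bigcup_{f\in\cF}f(U)$ and $\cF^{-1}=\{f^{-1}:f\in\cF\}$. The semigroup generated by $\cF$ is $\gen\cF^+$.

\subsection{Localized dynamics}
Following \cite{FNR}, $\cF\loc V$ consists of the restrictions of the maps $f\in\cF$ to $V\cap f^{-1}(V)$. Thus a measurable set $S$ is \emph{$\cF\loc V$-invariant} if, for each $f\in\cF$, almost every point of $S\cap V\cap f^{-1}(V)$ is mapped by $f$ into $S$.

A local diffeomorphism $\tilde f$ is \emph{sufficiently $\cC^1$-close} to $f$ if it is defined on a suitable compact subset of $\Dom(f)$ and is close enough to $f$ there in the $\cC^1$ sense. Closeness of graphs, which is used in \cite{FNR}, implies this. Finite families are compared member by member. No bound is imposed on the H\"older norms of perturbations.

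\subsection{Infima over balls}
For a bounded function $\varphi:M\to[0,\infty)$ and $s>0$, put
\[E_s\varphi(x):=\inf_{y\in B(x,s)}\varphi(y).\]
This is a Borel function, since $\{E_s\varphi<a\}$ is the union of the open balls $B(y,s)$ with $\varphi(y)<a$. Clearly
\begin{equation}\label{eq:E}
0\leq E_s\varphi\leq\varphi\qquad\text{and}\qquad E_s(\varphi+\psi)\geq E_s\varphi+E_s\psi .
\end{equation}

\section{Expanding blenders}\label{sec:local}

This section proves Theorem \ref{thm:local}.

\subsection{The transfer operator}
Since $\overline V$ is compact, there are maps $f_1,\dots,f_k\in\cF$, not necessarily distinct, open sets $U_1,\dots,U_k$ with compact closures which cover $\overline V$, and $\lambda\in(0,1)$ such that
\begin{equation}\label{eq:cover}
\overline{U_i}\subseteq\Dom(f_i),\qquad f_i(\overline{U_i})\subseteq V,\qquad m(D_xf_i)>\lambda^{-1}\ \text{ for }x\in\overline{U_i}.
\end{equation}
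Set $\cF_0=\{f_1,\dots,f_k\}$. Choose smooth functions $p_i:M\to[0,1]$ with compact supports $K_i\subseteq U_i$ such that $\sum_ip_i=1$ on $V$. Let $\Lambda$ be the sum of their Lipschitz constants, and \emph{fix $r>0$ with $\Lambda r<1$}. Then
\begin{equation}\label{eq:partition}
\sum_iE_sp_i\geq 1-\Lambda s>0\quad\text{on }V,\qquad 0<s\leq r.
\end{equation}

With $U_i$ and $\lambda$ fixed, \eqref{eq:cover} is a $\cC^1$-open condition on the maps. It therefore suffices to prove the conclusion of Theorem \ref{thm:local}, with this $r$, for \emph{arbitrary} $f_1,\dots,f_k\in\diffloc(M)$ satisfying \eqref{eq:cover}. Fix such maps and write $J_i(x)=|\det D_xf_i|$. As the sets $K_i$ are compact, there are $H,\alpha>0$ with
\begin{equation}\label{eq:holder}
|\log J_i(x)-\log J_i(y)|\leq H\dist(x,y)^\alpha\qquad\text{for }x,y\in K_i.
\end{equation}

Let $\cP$ be the set of bounded non-negative Borel functions on $M$ that vanish outside $V$. Define $\cL:=\sum_i\cL_i$, where
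\[\cL_i\varphi:=\Big(\frac{p_i\,\varphi}{J_i}\Big)\circ f_i^{-1}\ \text{ on }f_i(U_i),\qquad \cL_i\varphi:=0\ \text{ elsewhere}.\]
By \eqref{eq:cover}, $\cL$ maps $\cP$ into itself. It describes how densities evolve when a point $x$ moves to $f_i(x)$ with probability $p_i(x)$. In particular, no mass leaves an invariant set.

\begin{lemma}\label{lem:mass}
If $S\subseteq V$ is invariant under $\{f_1,\dots,f_k\}\loc V$ and $\varphi\in\cP$, then $\int_{V\setminus S}\cL\varphi\leq\int_{V\setminus S}\varphi$.
\end{lemma}

\begin{proof}
Almost every point of $S\cap U_i$ is mapped by $f_i$ into $S$, and $\varphi$ vanishes outside $V$. Changing variables,
\[\int_{V\setminus S}\cL_i\varphi=\int_{U_i\cap f_i^{-1}(V\setminus S)}p_i\varphi\leq\int_{V\setminus S}p_i\varphi .\]
Now sum over $i$.
\end{proof}

\begin{lemma}[Key Lemma]\label{lem:key}
For $\varphi\in\cP$ and $0<s\leq r$,
\[\int E_s(\cL\varphi)\ \geq\ (1-\Lambda s)\,e^{-Hs^\alpha}\int E_{\lambda s}\varphi .\]
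\end{lemma}

\begin{proof}
We claim that for each $i$ and each $x\in U_i$,
\begin{equation}\label{eq:pointwise}
E_s(\cL_i\varphi)(f_i(x))\cdot J_i(x)\ \geq\ e^{-Hs^\alpha}\,E_sp_i(x)\,E_{\lambda s}\varphi(x).
\end{equation}
We may assume $E_sp_i(x)>0$, so that $B(x,s)\subseteq K_i$. Let $z\in B(f_i(x),s)$, and join $f_i(x)$ to $z$ by a path of length less than $s$. As long as this path remains in the open set $f_i(U_i)$, its preimage has length less than $\lambda s$ by \eqref{eq:cover}, and so stays in $B(x,\lambda s)\subseteq K_i$. The path is thus confined to the compact subset $f_i(K_i)$ of $f_i(U_i)$, and cannot exit $f_i(U_i)$. Hence $z=f_i(y)$ with $y\in B(x,\lambda s)$. By \eqref{eq:holder},
\[\cL_i\varphi(z)=\frac{p_i(y)\,\varphi(y)}{J_i(y)}\geq\frac{E_sp_i(x)\,E_{\lambda s}\varphi(x)}{e^{Hs^\alpha}J_i(x)} .\]
Taking the infimum over $z$ proves the claim.

Integrate \eqref{eq:pointwise} over $U_i$, change variables on the left, and sum over $i$. Using \eqref{eq:E} we get
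\[\int E_s(\cL\varphi)\geq\sum_i\int E_s(\cL_i\varphi)\geq e^{-Hs^\alpha}\int\Big(\sum_iE_sp_i\Big)E_{\lambda s}\varphi .\]
Since $E_{\lambda s}\varphi$ vanishes outside $V$, the lemma follows from \eqref{eq:partition}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Replacing $S$ by $S\cap V$, assume $S\subseteq V$. Choose a compact set $C\subseteq S$ with $\leb(C)>0$. Let $O_n$ be its open $\lambda^nr$-neighbourhood and $\varphi_n$ the indicator function of $O_n$. We consider only $n$ so large that $O_n\subseteq V$. Note that $E_{\lambda^nr}\varphi_n=1$ on $C$.

Applying Lemma \ref{lem:key} with $s=r,\lambda r,\dots,\lambda^{n-1}r$ in turn gives
\[\int E_r(\cL^n\varphi_n)\geq\theta\int E_{\lambda^nr}\varphi_n\geq\theta\,\leb(C),\qquad\text{where }\ \theta:=\prod_{j=0}^\infty(1-\Lambda\lambda^jr)\,e^{-H(\lambda^jr)^\alpha}>0 .\]
The function $E_r(\cL^n\varphi_n)$ vanishes outside $V$, so at some point $z_n\in V$ it is at least $c:=\theta\,\leb(C)/\leb(V)$. This means that
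\[\cL^n\varphi_n\geq c\quad\text{on }B(z_n,r),\]
with $c>0$ independent of $n$. In particular $B(z_n,r)\subseteq V$. By Lemma \ref{lem:mass},
\[c\,\leb\big(B(z_n,r)\setminus S\big)\leq\int_{V\setminus S}\cL^n\varphi_n\leq\int_{V\setminus S}\varphi_n\leq\leb(O_n\setminus C)\longrightarrow0 .\]
Pass to a subsequence along which $z_n\to z\in\overline V$. Each point of $B(z,r)$ lies in $B(z_n,r)$ for all large $n$ in this subsequence. Hence $B(z,r)\subseteq V$, and $\leb(B(z,r)\setminus S)=0$ by Fatou's lemma. \qed

\begin{remark}
Regularity beyond $\cC^1$ entered only through \eqref{eq:holder}, to ensure $\theta>0$. The same proof works for $\cC^1$ maps whose functions $\log J_i$ have a modulus of continuity $\omega$ with $\sum_j\omega(\lambda^jr)<\infty$.
\end{remark}

\section{Stably ergodic actions on manifolds}\label{sec:global}

From now on $M$ is closed.

\subsection{Proof of Theorem \ref{thm:global}}\label{sec:proofA}
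Given an expanding blender $(V,\cF)$, take $\cF_0$ and $r$ from Theorem \ref{thm:local}. Fix a finite family $\cB$ of balls in $V$ such that each ball of radius $r$ in $V$ contains a member of $\cB$. For instance, take those balls of radius $r/2$ which lie in $V$ and are centred on a fixed finite $(r/3)$-dense subset of $M$.

\begin{lemma}\label{lem:global}
Let $G\subseteq\diff^{1+\alpha}(M)$ be a semigroup such that each member of $\cF_0$ is a restriction of an element of $G$. If
\begin{equation}\label{eq:global}
G^{-1}(V)=M\qquad\text{and}\qquad G(B)=M\ \text{ for all }B\in\cB,
\end{equation}
then $G$ is stably ergodic.
\end{lemma}

\begin{proof}
By compactness, \eqref{eq:global} holds with $G$ replaced by a finite subset $\cH$, and also by any sufficiently small perturbation $\tilde\cH$ of $\cH$. Enlarge $\cH$ so that it contains an extension of each member of $\cF_0$. Let $S$ be an $\tilde\cH$-invariant set of positive measure. Since $\tilde\cH^{-1}(V)=M$, we have $\leb(S\cap V)>0$. By Theorem \ref{thm:local}, $S$ contains some $B\in\cB$ mod $0$. It therefore contains $\tilde\cH(B)=M$ mod $0$.
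\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By hypothesis $(M,G)$ is an expanding blender. Minimality of $G^{-1}$ says that $G(B)=M$ for every ball $B$. So Lemma \ref{lem:global} applies with $V=M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pair}}
A small perturbation of $(f,g)$ changes any given finite set of words in $f,g$ only slightly. So it is enough to make $\gen{f,g}^+$ stably ergodic. On the circle, let $f$ be an irrational rotation and $g$ a smooth diffeomorphism with $g'>1$ on some interval. Each point is expanded by some $g\circ f^n$, and Theorem \ref{thm:global} applies.

Let $d\geq2$. We use the standard fact that on a connected manifold of dimension at least two, any bijection between two finite subsets extends to a compactly supported diffeomorphism.

Let $f$ be the time-one map of the gradient flow of a Morse function, and let $Q$ be the finite set of critical points. Every $f$-orbit converges to a point of $Q$ in each time direction. Take a small ball $W$ around a non-critical point, such that the maximum of the Morse function on $\overline W$ is less than its minimum on $f(\overline W)$. The closed discs $f^j(\overline W)$, $j\geq0$, are then pairwise disjoint and avoid $Q$. Choose a small ball $V$ with $\overline V\subseteq W$, and a set $Q'\subseteq W\setminus\overline V$ with $|Q'|=|Q|$.

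Let $\cD$ be the group of smooth diffeomorphisms of $M$ with compact support in $W$. Any point of $W$ can be sent into $V$ by an element of $\cD$ that expands at that point. So the restrictions $T|_{T^{-1}(V)}$, $T\in\cD$, form an expanding blender on $V$. Take the corresponding $\cF_0$ and $\cB$, and choose $T_1,\dots,T_N\in\cD$ such that
\begin{itemize}
\item[(a)] each member of $\cF_0$ is $T_j|_{T_j^{-1}(V)}$ for some $j$;
\item[(b)] $T_j(Q')\subseteq V$ for some $j$;
\item[(c)] for each $B\in\cB$, $Q'\subseteq T_j(B)$ for some $j$.
\end{itemize}
The complement of the disjoint discs $\overline V,f(\overline W),\dots,f^N(\overline W)$ is connected and contains $Q\cup Q'$. Let $\Psi$ be a diffeomorphism, compactly supported in this complement, which interchanges $Q$ and $Q'$. Define a diffeomorphism $\Phi$ by $\Phi=f^j\circ T_j^{-1}\circ f^{-j}$ on $f^j(W)$ for $1\leq j\leq N$, and $\Phi=\Psi$ elsewhere. It fixes $V$ pointwise and interchanges $Q$ and $Q'$. Put $g:=\Phi\circ f^{-1}\circ\Phi^{-1}$. Then
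\[w_j:=g^j\circ f^j=\Phi\circ f^{-j}\circ\Phi^{-1}\circ f^j=\Phi\circ T_j\qquad\text{on }W,\quad 1\leq j\leq N.\]

We check the hypotheses of Lemma \ref{lem:global} for $G=\gen{f,g}^+$. Since $w_j=T_j$ on $T_j^{-1}(V)$, the members of $\cF_0$ are restrictions of elements of $G$, by (a). For any $x\in M$, the sequence $g^n(x)$ converges to a point of $\Phi(Q)=Q'$. With $j$ as in (b), $w_j(g^n(x))\in V$ for large $n$, so $G^{-1}(V)=M$. Finally, for $B\in\cB$ and $j$ as in (c), the open set $w_j(B)$ contains $\Phi(Q')=Q$. Every backward $f$-orbit enters it, so $G(B)=M$. \qed

\subsection{Proof of Theorem \ref{thm:sphere}}
The closure $\overline G$ acts transitively on $\Sph^d$, so $G$ acts minimally. By the singular value decomposition, $\overline G$ contains a positive diagonal matrix $\mathrm{diag}(s_1,\dots,s_{d+1})$ with $s_{d+1}<1$. It also contains all matrices obtained by permuting these entries, as they are conjugate under $\mathrm{SO}(d+1)$. Multiplying the $d$ matrices given by cyclic permutations of $s_1,\dots,s_d$, we find
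\[\mathrm{diag}(t,\dots,t,t^{-d})\in\overline G,\qquad t=s_{d+1}^{-1}>1 .\]
This matrix fixes the point $(0,\dots,0,1)\in\Sph^d$, and its action has derivative $t^{d+1}\,\mathrm{Id}$ there. Composing with rotations, we see that every point is expanded by an element of $\overline G$, hence by a nearby element of $G$. Theorem \ref{thm:global} gives stable ergodicity.

Robust minimality follows from \cite[Theorem A]{BFMS}. That theorem states that a minimal, finitely generated semigroup $\Gamma$ of $\cC^1$ diffeomorphisms of a compact manifold remains minimal under $\cC^1$-small perturbations of its generators, provided each point $x$ admits $g\in\Gamma$ with $m(D_xg^{-1})>1$. \qed

\section{Some questions}\label{sec:questions}

\subsection{Ergodicity without quasi-conformality}
An infinite orbit-branch at $x$, given by a sequence of generators $g_1,g_2,\dots$, is \emph{quasi-conformal} if the derivatives $D_n=D_x(g_n\circ\dots\circ g_1)$ satisfy $\sup_n\|D_n\|/m(D_n)<\infty$. Question 7.4 of \cite{FNR} asks for a stably ergodic, finitely generated semigroup of $\cC^2$ diffeomorphisms for which, stably, almost no point has such a branch.

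\begin{proof}[Proof of Theorem \ref{thm:no-qc}]
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, let $u$ be a smooth diffeomorphism of $\R/\mathbb Z$ with $u'(0)=3$, and define $h(x,y)=A(u(x),u(y))$ on $\T^2$. The derivative of $h$ has positive entries everywhere, and $m(D_0h)=3(3-\sqrt5)/2>1$. Consider the maps $h\circ\tau$, where $\tau$ ranges over all translations. Each point is expanded by one of them, and any point is sent to any other by one of them. By Theorem \ref{thm:global} they generate a stably ergodic semigroup. The finite set witnessing this consists of words in a finite family $\cF$ of maps $h\circ\tau$, so all small perturbations of $\cF$ generate ergodic semigroups.

By compactness there is $\sigma>1$ such that every derivative $P=(P_{ij})$ of every map $\cC^1$-close to a member of $\cF$ has positive entries and satisfies $P_{11}P_{22}+P_{12}P_{21}\geq\sigma|\det P|$. Put $q(v)=v_1v_2$. For $v$ in the positive quadrant,
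\[q(Pv)\geq(P_{11}P_{22}+P_{12}P_{21})\,q(v)\geq\sigma|\det P|\,q(v).\]
So if $D$ is a product of $n$ such matrices and $v=(1,1)$, then
\[\|D\|^2\geq\tfrac12|Dv|^2\geq q(Dv)\geq\sigma^n|\det D|=\sigma^n\|D\|\,m(D).\]
Thus $\|D\|/m(D)\geq\sigma^n$ along every orbit-branch.
\end{proof}

\subsection{Non-uniform expansion}
On the circle, Sullivan's argument needs exponential expansion only on a set of positive measure; see \cite{DKN}. The proof of Lemma \ref{lem:key} uses expansion at every point of $\overline V$, and leaves the following open.

\begin{question}
Let $G\subseteq\diff^{1+\alpha}(M)$ be a finitely generated group acting minimally. Suppose that almost every $x$ admits a sequence of generators $g_1,g_2,\dots$ with $\limsup_n\frac1n\log m\big(D_x(g_n\circ\dots\circ g_1)\big)>0$. Must $G$ be ergodic?
\end{question}

\end{document}
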